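# Polynomial bounds in the Gromov–Milman problem on round restrictions of real forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For even $d$, let $n(d,k)$ be the least $n$ such that every real form of degree $d$ on $\mathbb R^n$ is proportional to $|x|^d$ on some $k$-dimensional subspace. Dol'nikov and Karasev proved that $n(d,k)$ is finite, without an explicit bound. We prove that it grows polynomially in $k$ for every even $d$. For quartics we show that its order is exactly $k^3$, which settles the first open case of the quantitative Gromov–Milman conjecture. For systems of quadratic forms we determine the exact threshold.

## 1. Introduction

A *form* is a homogeneous real polynomial. A form $f$ of even degree $d$ on Euclidean space $\mathbb R^n$ is *round* on a subspace $L$ if $f(x)=c|x|^d$ on $L$ for some $c\in\mathbb R$.

Let $n(d,k;m)$ be the least $n$ such that any $m$ forms of degree $d$ on $\mathbb R^n$ are round on a common $k$-dimensional subspace. By restriction, the same then holds in all larger dimensions. Put $n(d,k)=n(d,k;1)$. Throughout, $k\ge2$.

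### Previous results

Gromov and Milman conjectured that $n(d,k)$ is finite, and in a stronger version that a dimension of order $k^d$ suffices [M]; see also [DK]. This is an exact algebraic version of Dvoretzky's theorem.

* The value $n(2,k)=2k-1$ is classical. The case $k=2$ follows from a topological argument [M, DK].
* Burago, Ivanov and Tabachnikov [BIT] showed that the direct topological approach fails in general.
* Dol'nikov and Karasev [DK] proved finiteness for all $d$ and $k$, using a Borsuk–Ulam theorem for $p$-groups. For even $d\ge4$ and general $k$, their proof gives no explicit bound. To my knowledge, no bound polynomial in $k$ was known for any even $d\ge 4$.
* Klartag and Moshe [KM] recently proved that the dependence on $1/\varepsilon$ in Dvoretzky's theorem is polynomial. Their dimension tends to infinity as $\varepsilon\to0$, so it does not bound $n(d,k)$.

The problem for several quadratic forms has mainly been studied for $m$ complex Hermitian forms, where a common round subspace is a quantum error-correcting code. The method of Knill, Laflamme and Viola [KLV] gives a bound of order $km^2$, over $\mathbb R$ or $\mathbb C$. Weaver [W2] conjectured that the Hermitian threshold is $(m+1)(k-1)+1$. Zhang [Z], as reported in [L], proved that $(m+1)k-1$ suffices. Liu [L] proved the conjecture for $k=2$.

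### New results

**Theorem 1.** For every even $d\ge4$,
$$n(d,k)\le (2k-1)^{(d-1)!!},\qquad\text{where }(d-1)!!=1\cdot3\cdots(d-1),\tag{1}$$
and
$$n(d,k)\le k^{\,4(d+1)^{2+\log_2 d}}.\tag{2}$$
Moreover, $n(d,k;m)\le\big(m(m+1)k\big)^{(d-1)!!}$ for all $m\ge1$.

Bound (1) is better for small $d$, and bound (2) for large $d$. Their proofs are independent.

**Theorem 2.** For quartic forms,
$$\frac{k^3}{24}\le n(4,k)\le\binom{2k}{3}+2k-1\le\frac43k^3 .$$

**Theorem 3.** For all $m\ge1$,
$$n(2,k;m)=(m+1)(k-1)+1.$$

Theorem 3 is the real symmetric version of Weaver's conjecture, for every $k$. Section 6 gives a consequence for isometric Euclidean subspaces of subspaces of $L_d$.

We do not obtain the conjectured exponent $d$ when $d\ge6$. We also do not prove the complex Hermitian version of Theorem 3.

### The method

The starting point is the mechanism that produces anticliques in Weaver's quantum Ramsey theorem [W1], which goes back to [KLV]. Given a space $\mathcal V$ of matrices, one chooses each new vector orthogonal to $\mathcal Vv_1,\dots,\mathcal Vv_r$. These are linear conditions, and they remove all cross terms. The remaining diagonal terms are then balanced by Tverberg's theorem.

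We use this idea in two ways.

In Sections 2–4 we apply it to an infinitesimal perturbation of a frame. Linear conditions remove the first-order terms, and Clifford matrices balance the second-order terms. This produces a subspace on which $f$ is *divisible* by $|x|^2$, and we then induct on the degree.

In Section 5 we apply it to blocks. We remove the cross terms of low degree and balance the rest by a topological Tverberg argument. Each round doubles the degree up to which the form is controlled. The use of iterated $p$-group symmetry is inspired by [DK].

## 2. A minimum principle

The device of summing second variations at a minimum is used for quantum codes in [Z] and [L]. Compare also Lemma 2 of Beraldo [B], on homogeneous polynomial maps. We claim no novelty for the following formulation.

**Lemma 4.** Let $V\ne0$ and $U_1,\dots,U_r$ be finite-dimensional real vector spaces. Let $P_j:V\to U_j$ be homogeneous polynomial maps of degrees $d_j\ge1$. Suppose that for every $x\in V$ there are $w_1,\dots,w_N\in V$, not all zero, such that for every $j$,
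$$DP_j(x)w_s=0\quad(1\le s\le N),\qquad \sum_{s=1}^N D^2P_j(x)[w_s,w_s]=0 .$$
Then the $P_j$ have a common nonzero zero.

*Proof.* Choose Euclidean norms on all the spaces and a common multiple $a$ of the $d_j$. Put
$$P=(P_1,\dots,P_r),\qquad \varphi(u_1,\dots,u_r)=\sum_j|u_j|^{2a/d_j},\qquad E=\varphi\circ P.$$
Then $E$ is a nonnegative form of degree $2a$. Let $\mu$ be its minimum on the unit sphere, attained at $x$. Take $w_1,\dots,w_N$ as in the hypothesis for this $x$.

The polynomial $E(v)-\mu|v|^{2a}$ is nonnegative on $V$ and vanishes at $x$. Its Hessian at $x$ is therefore positive semidefinite, so
$$D^2E(x)[w,w]\ \ge\ \mu\big(2a|w|^2+4a(a-1)\langle x,w\rangle^2\big)\ \ge\ 2a\mu|w|^2$$
for all $w$. Since $DP(x)w_s=0$, the chain rule gives
$$\sum_sD^2E(x)[w_s,w_s]=D\varphi(P(x))\Big[\sum_sD^2P(x)[w_s,w_s]\Big]=0 .$$
Hence $\mu\sum_s|w_s|^2\le0$. Thus $\mu=0$ and $P(x)=0$. ∎

## 3. Making forms divisible by $|x|^2$

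Write $\sigma(y)=y_1^2+\dots+y_k^2$. Let $R_e$ be the space of forms of degree $e$ in $y_1,\dots,y_k$, with $R_e=0$ for $e<0$.

We need real symmetric matrices $\gamma_1,\dots,\gamma_k$ that anticommute and square to the identity. With $N=2^k$, take the $N\times N$ matrices
$$\gamma_i=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(i-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes I_2^{\otimes(k-i)} .$$
Then $\gamma(y)=\sum_i y_i\gamma_i$ satisfies
$$\gamma(y)^T=\gamma(y),\qquad\gamma(y)^2=\sigma(y)I_N.\tag{3}$$

Regard $R_e^N$ as a space of row vectors. Let $\mathcal M_e$ be the image of the linear map
$$R_e^N\longrightarrow (R_{e+1}/\sigma R_{e-1})^N,\qquad v\longmapsto v\gamma \bmod\sigma .$$

**Lemma 5.** For $e\ge0$, we have $\dim\mathcal M_e\le N\binom{e+k-2}{e}$.

*Proof.* By (3), the kernel contains $u\gamma$ for every $u\in R_{e-1}^N$. The map $u\mapsto u\gamma$ is injective, because $u\gamma=0$ implies $\sigma u=0$. Therefore
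$$\dim\mathcal M_e\le N(\dim R_e-\dim R_{e-1})=N\binom{e+k-2}{e}.\qquad∎$$

**Theorem 6.** Let $f_1,\dots,f_r$ be forms on $\mathbb R^n$ of degrees $d_j\ge1$. If
$$n>\sum_{j=1}^r\binom{d_j+k-3}{d_j-1},\tag{4}$$
then there is a nonzero linear map $X:\mathbb R^k\to\mathbb R^n$ such that every $f_j(Xy)$ is divisible by $\sigma(y)$.

*Proof.* We apply Lemma 4 to $V=\mathbb R^{n\times k}$ and the maps
$$P_j:V\to R_{d_j}/\sigma R_{d_j-2},\qquad P_j(X)=f_j(Xy)\bmod\sigma .$$
Write $\nabla f_j$ for the gradient, as a row vector, and $\nabla^2f_j$ for the Hessian matrix. For $W\in V$,
$$DP_j(X)W=\nabla f_j(Xy)\,Wy \bmod\sigma,$$
$$D^2P_j(X)[W,W]=(Wy)^T\,\nabla^2f_j(Xy)\,(Wy)\bmod\sigma .$$

Fix $X$. For $\xi\in\mathbb R^{n\times N}$, the row vector $\nabla f_j(Xy)\,\xi$ belongs to $R_{d_j-1}^N$. So we have a linear map
$$\mathbb R^{n\times N}\to\bigoplus_j\mathcal M_{d_j-1},\qquad \xi\mapsto\big(\nabla f_j(Xy)\,\xi\,\gamma(y)\bmod\sigma\big)_j .$$
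By Lemma 5 and (4), its target has dimension less than $nN$. Choose $\xi\neq0$ in its kernel.

Let $e_1,\dots,e_N$ be the standard basis of $\mathbb R^N$, and define $W_s\in V$ by
$$W_sy=\xi\,\gamma(y)\,e_s\qquad(1\le s\le N).$$
The choice of $\xi$ says exactly that $DP_j(X)W_s=0$ for all $j$ and $s$. By (3),
$$\sum_s(W_sy)(W_sy)^T=\xi\,\gamma(y)\gamma(y)^T\xi^T=\sigma(y)\,\xi\xi^T .$$
In particular, the $W_s$ are not all zero. The same identity gives
$$\sum_s(W_sy)^T\,\nabla^2f_j(Xy)\,(W_sy)=\sigma(y)\operatorname{tr}\big(\nabla^2f_j(Xy)\,\xi\xi^T\big),$$
which is zero modulo $\sigma$. Thus the hypothesis of Lemma 4 holds at every $X$. ∎

**Corollary 7.** Let $f_1,\dots,f_m$ be forms of degree $d\ge2$ on $\mathbb R^n$, and let $K\ge2$. If
$$n\ge K+m\binom{K+d-3}{d-1},$$
then there is a $K$-dimensional subspace $L$ such that every $f_j|_L$ is $|x|^2$ times a form of degree $d-2$ on $L$.

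*Proof.* Apply Theorem 6, with $K$ in place of $k$, to $f_1,\dots,f_m$ and the extra form $|x|^2$. The extra form contributes $K-1$ to the right side of (4), so (4) holds.

The resulting $X$ satisfies $|Xy|^2=c\,\sigma(y)$ for a constant $c$. Since $X\neq0$, we have $c>0$. Hence $c^{-1/2}X$ is an isometric embedding, and its range is the required $L$. ∎

## 4. Induction on the degree

Put $n(0,k;m)=k$, since constants are round.

**Proposition 8.** Let $d\ge2$ be even, and suppose $K=n(d-2,k;m)$ is finite. Then
$$n(d,k;m)\le K+m\binom{K+d-3}{d-1}.$$

*Proof.* Corollary 7 gives a $K$-dimensional subspace $L$ on which $f_j=|x|^2g_j$, where $g_j$ is a form of degree $d-2$. By the definition of $K$, all the $g_j$ are round on some $k$-dimensional subspace of $L$. So are the $f_j$. ∎

**Proof of Theorem 3.** Proposition 8 with $d=2$ gives
$$n(2,k;m)\le k+m(k-1)=(m+1)(k-1)+1.$$

For the lower bound we use the example of [W2]. Write $\mathbb R^{(m+1)(k-1)}$ as an orthogonal sum of $m+1$ spaces of dimension $k-1$. Let $q_0,\dots,q_m$ be the squared norms of the components.

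Suppose $q_1,\dots,q_m$ are round on a $k$-dimensional subspace $L$. Then so is $q_0=|x|^2-q_1-\dots-q_m$. Each $q_j$ has rank less than $k$, so it must vanish on $L$. This contradicts $\sum_jq_j=|x|^2$. ∎

**Proof of Theorem 2.** We have $n(2,k)=2k-1$, so Proposition 8 gives
$$n(4,k)\le 2k-1+\binom{2k}{3}=\tfrac43k^3-2k^2+\tfrac83k-1\le\tfrac43k^3 .$$

The lower bound is the standard parameter count, which works for every even $d$. Let $\Delta$ be the dimension of the space of forms of degree $d$ on $\mathbb R^n$. The pairs $(L,f)$, with $\dim L=k$ and $f$ round on $L$, form a vector bundle over the Grassmannian. Its total space has dimension
$$k(n-k)+\Delta-\binom{k+d-1}{d}+1 .$$
If $(L,f)\mapsto f$ is surjective, this number is at least $\Delta$, by Sard's theorem. Hence $kn\ge\binom{k+d-1}{d}\ge k^d/d!$, that is,
$$n(d,k)\ge k^{d-1}/d!.$$
Taking $d=4$ completes the proof. ∎

**Proof of (1) and of the bound for $m$ forms.** For $d\ge4$ and $K\ge2$,
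$$K+m\binom{K+d-3}{d-1}\le m\big(K+(K-1)^{d-1}\big)\le mK^{d-1}.$$
For $m=1$ this gives $n(d,k)\le n(d-2,k)^{d-1}$. Since $n(2,k)=2k-1$, bound (1) follows.

In general, put $a_d=m\,n(d,k;m)$. Then $a_2\le m(m+1)k$, and for $d\ge4$,
$$a_d\le m^2\,n(d-2,k;m)^{d-1}\le a_{d-2}^{\,d-1}.$$
This proves the last assertion of Theorem 1. ∎

## 5. A smaller exponent for large degree

We now prove (2). Fix an even $d\ge4$ and a form $f$ of degree $d$ on $\mathbb R^n$. Call a polynomial on $\mathbb R^k$ *radial* if it is a polynomial in $\sigma$.

### Two cited results

**Designs** (Kane [K]). Let $\Gamma$ be a compact connected Lie group. Let $\mathcal F$ be a translation-invariant space of continuous real functions on $\Gamma$, of dimension at most $D$. For every integer $p\ge D^2$ there are $g_1,\dots,g_p\in\Gamma$, not necessarily distinct, such that $\frac1p\sum_a\psi(g_a)$ is the Haar mean of $\psi$ for all $\psi\in\mathcal F$.

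**A Borsuk–Ulam theorem** (Volovikov [V]). Let $p$ be prime, and let $G=(\mathbb Z/p)^M$ act freely and cellularly on a finite $(B-2)$-connected complex $Y$. Let $U$ be a real representation of $G$ with $U^G=0$ and $\dim U<B$. Then every continuous equivariant map $Y\to U$ has a zero.

The polynomials of degree at most $d$ on $\mathbb R^k$ form a space of dimension
$$\binom{k+d}{d}=k^d\prod_{i=1}^d\Big(\frac1k+\frac1i\Big)\le k^d,$$
because $k\ge2$ and $d\ge4$. The matrix coefficients of $SO(k)$ acting on this space therefore span a space of dimension at most $k^{2d}$.

Choose a prime $p$ with $k^{4d}\le p\le2k^{4d}$. Kane's theorem gives $g_a\in SO(k)$, indexed by $a\in\mathbb Z/p$, such that
$$\frac1p\sum_{a}\phi(g_ay)\ \text{ is radial whenever }\deg\phi\le d.\tag{5}$$

### The doubling step

A *system of $M$ blocks* is a family of linear isometric embeddings $X_1,\dots,X_M:\mathbb R^k\to\mathbb R^n$ with mutually orthogonal ranges. Decompose
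$$f(X_1y_1+\dots+X_My_M)$$
into components that are homogeneous in each vector variable $y_i\in\mathbb R^k$.

Call the system *$j$-good* if, for each $i$, every component of degree less than $j$ in $y_i$ depends on $y_i$ only through $\sigma(y_i)$. Every system is $1$-good. If a single block is $j$-good for some $j>d$, then $f$ is round on its range.

**Lemma 9.** Put $B=(Mpk)^d$. If there is a $j$-good system of $MB$ blocks, then there is a $2j$-good system of $M$ blocks.

*Proof.* Label the given blocks $X_{i,b}$, with $1\le i\le M$ and $1\le b\le B$.

*Step 1: obtaining cyclic symmetry.* Let $J$ be the set of nonnegative arrays $t=(t_{b,a})$, with $1\le b\le B$ and $a\in\mathbb Z/p$, such that $\sum t_{b,a}^2=1$ and, for each $b$, at most one $t_{b,a}$ is nonzero.

Squaring the entries identifies $J$ with the $B$-fold join of a $p$-point set. Hence $J$ and $J^M$ are $(B-2)$-connected. The group $G=(\mathbb Z/p)^M$ acts freely on $J^M$ by shifting the index $a$ separately in each factor.

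For $\mathbf t=(t^1,\dots,t^M)\in J^M$, define a form in the vector variables $z_{i,a}\in\mathbb R^k$ by
$$H_{\mathbf t}(z)=f\Big(\sum_{i,b,a}t^i_{b,a}\,X_{i,b}\,z_{i,a}\Big).$$
It lies in the space $\mathcal H$ of forms of degree $d$ in $Mpk$ variables, and $\dim\mathcal H<B$. The group $G$ acts on $\mathcal H$ by shifting the second index of the variables. The map $\mathbf t\mapsto H_{\mathbf t}$ is continuous and equivariant.

Apply Volovikov's theorem with $U=\mathcal H/\mathcal H^G$. We obtain $\mathbf t$ such that $H=H_{\mathbf t}$ is $G$-invariant.

*Step 2: the new blocks.* Put
$$X'_i=\sum_{b,a}t^i_{b,a}\,X_{i,b}\,g_a .$$
Each $b$ occurs in at most one nonzero term, and $\sum_{b,a}(t^i_{b,a})^2=1$. So the $X'_i$ are isometric embeddings with mutually orthogonal ranges. The form $f(\sum_iX'_iy_i)$ is obtained from $H$ by substituting $z_{i,a}=g_ay_i$.

*Step 3: the new system is $2j$-good.* Fix $i$ and $e<2j$. Let $H^{(e)}$ be the part of $H$ of total degree $e$ in the variables $(z_{i,a})_{a\in\mathbb Z/p}$. It is $G$-invariant.

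Consider a component for the old system that contributes to $H^{(e)}$. Its total degree in the blocks $X_{i,1},\dots,X_{i,B}$ is less than $2j$. So it has degree at least $j$ in at most one of these blocks. Since the old system is $j$-good, the component is radial in each of the others. The variable of each block $X_{i,b}$ is replaced in $H$ by a multiple of a single $z_{i,a}$. Therefore $H^{(e)}$ is a sum of terms
$$\phi(z_{i,a})\ \prod_{c\in\mathbb Z/p}\sigma(z_{i,c})^{m_c}\ \Psi,$$
where $\deg\phi\le d$ and $\Psi$ involves only variables $z_{i',c}$ with $i'\ne i$.

Averaging over the $i$th factor of $G$ does not change $H^{(e)}$. Perform this average term by term, and then substitute $z_{i,c}=g_cy_i$. The displayed term becomes
$$\Big(\frac1p\sum_{c}\phi(g_{a+c}\,y_i)\Big)\ \sigma(y_i)^{\sum_c m_c}\ \Psi .$$
By (5), this depends on $y_i$ only through $\sigma(y_i)$.

Hence the part of $f(\sum_l X'_ly_l)$ of degree $e$ in $y_i$ is radial in $y_i$, and so is each of its components. This holds for all $i$ and all $e<2j$. ∎

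**Proof of (2).** Let $h=\lfloor\log_2d\rfloor+1$, so that $2^h>d$. Define
$$M_0=1,\qquad M_{s+1}=M_s(M_spk)^d.$$
Then $M_spk=(pk)^{(d+1)^s}$.

If $n\ge kM_h$, there is a system of $M_h$ blocks, and it is $1$-good. Applying Lemma 9 $h$ times gives a single $2^h$-good block, on whose range $f$ is round. Since $pk\le k^{4d+2}$,
$$n(d,k)\le kM_h\le k^{(4d+2)(d+1)^h}\le k^{4(d+1)^{2+\log_2d}} .$$
This completes the proof of Theorem 1. ∎

## 6. Isometric Euclidean subspaces

**Corollary 10.** For each even $d$ there is $c_d>0$ such that every $n$-dimensional subspace of real $L_d$ contains an isometric copy of $\ell_2^k$ whenever $k\le n^{c_d}$. For $d=4$ this holds whenever $k\le(3n/4)^{1/3}$. Conversely, if $k\ge(24n)^{1/3}$, some $n$-dimensional subspace of $L_4$ contains no isometric copy of $\ell_2^k$.

*Proof.* On a finite-dimensional subspace of $L_d$, the function $\|x\|^d$ is a positive definite form of degree $d$. Choose any Euclidean structure on the subspace. Wherever this form is round, the norm is Euclidean. Theorems 1–3 now give the first two statements.

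For the converse we may assume $k\le n$. Let $\Delta$ be the dimension of the space of quartic forms on $\mathbb R^n$. Consider the triples $(L,q,f)$ in which $L$ is a $k$-dimensional subspace, $q$ is a quadratic form on $L$, and $f|_L=q^2$. They form a manifold of dimension
$$k(n-k)+\binom{k+1}{2}+\Delta-\binom{k+3}{4}\ <\ \Delta+kn-\frac{k^4}{24}\ \le\ \Delta .$$
So the forms $f$ that occur in such a triple have measure zero.

Fourth powers of linear forms span the space of quartic forms. Hence the set of forms $\sum_{i}x_i^4+\sum_s\lambda_s(x)^4$, with finitely many linear forms $\lambda_s$, has nonempty interior. Choose a form in this set that occurs in no triple. It is the fourth power of the norm of an $n$-dimensional subspace of $L_4$, and that subspace contains no isometric copy of $\ell_2^k$. ∎
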